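\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\XX}{\mathcal X}
\newcommand{\DD}{\mathcal D}
\newcommand{\op}{\mathrm{op}}
\newcommand{\spec}{\operatorname{spec}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\qed}{\hfill$\square$\medskip}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]

\begin{document}

\title{Extended States of the Anderson Model\\ on Hyperbolic Lattices and Other Nonamenable Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the weakly disordered Anderson model has an interval of purely absolutely continuous spectrum on every regular hyperbolic lattice, and on every Cayley graph of a nonamenable group with the rapid decay property. On an arbitrary nonamenable Cayley graph we prove that continuous spectrum is present. Both results follow from a criterion that compares a Lyapunov exponent of the Green function with the entropy of the random walk. The exponent is constructed by subadditivity, from a Harnack inequality that holds outside events of small probability. The criterion is proved by a first moment count of resonances, which needs no tree structure.
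\end{abstract}

\section{Introduction}

Quantum transport in disordered media of exponential volume growth has been studied on trees (\cite{Kl,ASW,FHS,AW1,AL} and references), and more recently on hyperbolic lattices, which can be built from microwave resonators \cite{KFH}. The central question is whether extended states, that is, absolutely continuous spectrum, survive the addition of an independent random potential. They do not if the potential is strong \cite{AM}. If it is weak, they survive on a regular tree \cite{Kl}, where the removal of a vertex splits the graph into independent branches. A hyperbolic lattice has no such splitting. Simulations indicate that it has an extended phase \cite{CMB}, but to our knowledge the presence of continuous spectrum has not been proved. In this paper we prove that the extended phase exists, on these lattices and on a large class of other nonamenable graphs.

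The operator we study is
\begin{equation}
(Hf)(x)=\sum_{y\sim x}f(y)+V(x)f(x),\qquad f\in\ell^2(\XX),
\end{equation}
where $\XX$ is an infinite connected simple graph. We write $H=A+V$, where $A$ is the adjacency operator. The graph distance is $d(x,y)$, and $B_R$ is the ball of radius $R$ about a fixed vertex $o$. The following assumptions are in force throughout.
\begin{itemize}
\item[{\bf A1:}] (Homogeneity) The graph has finite degree $q$. A group $\Gamma$ acts on it by automorphisms, transitively on vertices, and the stabilizer $K$ of $o$ is finite.
\item[{\bf A2:}] (Nonamenability) The norm $r=\|A\|$ satisfies $r<q$. By Kesten's theorem this says that $\Gamma$ is nonamenable \cite{Wo}.
\item[{\bf A3:}] (Disorder) The $V(x)$ are independent, with a common density that is supported in $[v_-,v_+]$, bounded by a constant $M$, and bounded away from zero on compact subsets of $(v_-,v_+)$.
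\end{itemize}
For a finitely supported function $w$ on $\XX$, put $\tilde w(g)=w(go)/|K|$, and let $\|w\|_\op$ be the norm of $f\mapsto\tilde w*f$ on $\ell^2(\Gamma)$. One more assumption is used only where stated.
\begin{itemize}
\item[{\bf A4:}] (Rapid decay) There are $C,\beta$ such that $\|w\|_\op\le C(1+R)^\beta\|w\|_2$ whenever $w$ is supported in $B_R$.
\end{itemize}
Every Cayley graph of a finitely generated nonamenable group satisfies A1 and A2. Assumption A4 holds if $\Gamma$ has the rapid decay property. All Gromov hyperbolic groups have it \cite{Jol,dlH}, and so do their products with each other and with $\mathbb Z^d$, Coxeter groups, and mapping class groups \cite{Ch}. In particular A1, A2 and A4 hold for the graph of every regular tessellation of the hyperbolic plane. We call these graphs hyperbolic lattices.

Almost surely the spectrum of $H$ is $\spec(A)+[v_-,v_+]$. Its top is $E_+=r+v_+$, and we set
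\[
\Sigma^\circ=\spec(A)+(v_-,v_+).
\]
Let $G(x,y;z)$ be the kernel of $(H-z)^{-1}$. Call $E\in\mathbb R$ {\em regular} if, for every finite set $\Lambda$ (possibly empty), the matrix elements of the resolvent of $H$ restricted to $\XX\setminus\Lambda$ converge almost surely to finite limits as $z=E+i\eta$, $\eta\downarrow0$. Almost every $E$ is regular, by the existence of boundary values of Borel transforms and Fubini's theorem. At such $E$ we write $G(x,y;E)$ for the limit.

Let $X_n$ be the simple random walk from $o$, independent of $V$, and let $p_n$ be its law. The symbols $\PP$ and $\EE$ refer to both sources of randomness. The entropy of the walk is
\[
h=\lim_{n\to\infty}\frac{h_n}{n},\qquad h_n=-\sum_xp_n(x)\log p_n(x),
\]
and $-\frac1n\log p_n(X_n)\to h$ almost surely \cite{KV}. The quantity to be compared with $h$ is given by the following lemma.

\begin{lem}\label{lem:lyap}
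For every regular $E$, the limit
\begin{equation}
L(E)=-\lim_{n\to\infty}\frac1n\log|G(o,X_n;E)|
\end{equation}
exists in $L^1(\PP)$ and is a constant in $[0,\infty)$. With $u_n(E)=-\EE\log|G(o,X_n;E)|$,
\begin{equation}\label{fekete}
L(E)=\inf_{n\ge1}\frac{u_n(E)+8M}{n}.
\end{equation}
\end{lem}

Let $\DD$ be the deterministic set of regular $E\in\Sigma^\circ$ such that $L(E)<h$.

\begin{theo}[Delocalization criterion]\label{th:crit}
Assume A1--A3.
\begin{itemize}
\item[(i)] Almost surely $H$ has no eigenvalue in $\DD$. If $B\subset\DD$ is a Borel set of positive Lebesgue measure, then $1_B(H)\ne0$ almost surely.
\item[(ii)] If A4 holds, then almost surely the spectrum of $H$ in $\DD$ is purely absolutely continuous. Without A4, the same is true on the part of $\DD$ where $L(E)<2\log(q/r)$.
\end{itemize}
\end{theo}

We verify the criterion under the explicit condition
\begin{equation}\label{weak}
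\EE\log\big(r+v_+-V(o)\big)<\log q .
\end{equation}
By Jensen's inequality it suffices that $v_+-\EE V(o)<q-r$. Thus (\ref{weak}) holds for $V=\lambda V_0$ with $\lambda$ small, and for the uniform law on $[-\lambda,\lambda]$ with $\lambda<q-r$.

\begin{theo}[Absolutely continuous spectrum]\label{th:ac}
Assume A1--A4 and (\ref{weak}). There is $\delta>0$ such that, almost surely, the interval $(E_+-\delta,E_+)$ lies in the spectrum of $H$ and the spectrum there is purely absolutely continuous.
\end{theo}

Without rapid decay we can still exclude complete localization.

\begin{theo}[Continuous spectrum]\label{th:cont}
Assume A1--A3 and (\ref{weak}). Then $\DD\cap(E_+-\delta,E_+)$ has positive Lebesgue measure for every $\delta>0$. In particular $H$ almost surely has continuous spectrum. If $V=\lambda V_0$ and $\spec(A)$ contains an interval $[r-\delta_0,r]$ with $\delta_0>0$, then the measure of $\DD$ stays bounded away from zero as $\lambda\to0$.
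\end{theo}

The last hypothesis holds on hyperbolic lattices (see Section \ref{sec:cont}), so their absolutely continuous spectrum is not confined to the thin tail $(r,E_+)$. Since the spectrum is pure point at strong disorder \cite{AM}, the spectral type changes with the disorder strength on every nonamenable Cayley graph.

The closest earlier results are those of Aizenman and Warzel on regular trees. In \cite{AW1} they proved the criterion of Theorem \ref{th:crit}(ii) there, and also a sharper one based on fractional moments. In \cite{AW2} they showed that extended states reach the band edge at weak disorder. The resonance mechanism that we use is theirs. Their proof relies on independent branches, both to bound a second moment and to compare the imaginary parts of the Green function at different sites. In \cite{AW3} they gave a criterion for absence of point spectrum on general graphs, conditional on estimates for tunneling amplitudes. Extended states are also known on trees of finite cone type \cite{KLW}, on Bethe strips \cite{KS,Sh} and on weighted antitrees \cite{Sa}, and a mobility edge has been established on trees of large degree \cite{AL}. A recent preprint \cite{OAI} obtains absolutely continuous spectrum on $\mathbb Z^d$, $d\ge3$, for weak uniform disorder. None of these works covers a hyperbolic lattice, or a product of two trees.

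Our construction of $L(E)$ adapts an idea from the work of Nolen and Xin \cite{NX} on KPP fronts in temporally random flows. They replace the missing principal eigenvalue by the Lyapunov exponent of an operator with random potential. They construct this exponent, and the associated rate function $S(c)$, by subadditivity and by Harnack inequalities that hold outside events of small probability, one of them taken from \cite{CM}. The front then invades the rays on which the reaction rate $f'(0)$ exceeds $S(c)$. Our criterion has a similar form, with $L(E)$ in the place of $S(c)$, and $h$ in that of $f'(0)$. The Green function is not positive, so subadditivity is not automatic. It is restored by the Harnack inequality of Lemma \ref{lem:har}. The remaining new step is to regard a resonance as an alignment of two columns of the resolvent. Nonamenability limits the probability of such alignments, and this replaces the independence of branches.

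Section \ref{sec:crit} derives Theorem \ref{th:crit} from several lemmas. Sections \ref{sec:ac} and \ref{sec:cont} contain the proofs of Theorems \ref{th:ac} and \ref{th:cont}. The two lemmas on resonances are proved in Section \ref{sec:res}, and Section \ref{sec:concl} lists what remains open. The estimates on the Green function and the construction of $L(E)$ are given in two appendices.

\section{Proof of Theorem \ref{th:crit}}\label{sec:crit}

Let $z=E+i\eta$ with $\eta>0$. We suppress $z$ when it is clear. The kernel $G$ is symmetric. Put
\[
\xi_x=(H-z)^{-1}\delta_x,\qquad e_x=\xi_x/\|\xi_x\|,
\]
so that $\eta\|\xi_x\|^2=\im G(x,x)$. Let $G^y$ be the resolvent of $H$ restricted to $\XX\setminus\{y\}$, extended by zero, and let
\[
\psi_y=\delta_y-G^yA\delta_y,\qquad \sigma_y=z+\langle A\delta_y,G^yA\delta_y\rangle .
\]
These do not depend on $V(y)$, and $\psi_y(y)=1$, $\im\sigma_y>0$. Applying $H-z$ to both sides verifies the Schur formulas
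\begin{equation}\label{schur}
\xi_y=\frac{\psi_y}{V(y)-\sigma_y},\qquad \xi_x=G^y\delta_x+\psi_y(x)\,\xi_y .
\end{equation}
The next three lemmas are proved in Appendix A.

\begin{lem}[Harnack inequality]\label{lem:har}
Let $x,y,w\in\XX$ and $\epsilon>0$. Conditionally on the potential off $y$, each of the events
\begin{align}
|G(x,w)|&<\epsilon\,|G(x,y)|\,|G(y,w)|,\label{har1}\\
|\langle e_y,\xi_x\rangle|&<\epsilon\,|G(x,y)|\,\|\xi_y\|\label{har2}
\end{align}
has probability at most $8M\epsilon$.
\end{lem}

\begin{lem}\label{lem:mom}
We have $\PP(|G(x,x)|\ge1/\epsilon)\le2M\epsilon$ and $\PP(|G(x,y)|>1/\epsilon)\le10M\epsilon$. Uniformly for $z$ in a bounded set,
\begin{equation}\label{logmom}
\EE\log^2|G(x,y)|\le C(1+d(x,y))^2 .
\end{equation}
\end{lem}

By Fatou's lemma, the unconditional bound for (\ref{har1}), the bound on $\PP(|G(x,y)|>1/\epsilon)$, and (\ref{logmom}) also hold at regular energies. In particular $G(x,y;E)\ne0$ almost surely.

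A random kernel $f(x,y)$ is {\em covariant} if it is unchanged when an element of $\Gamma$ moves $x$, $y$ and the potential simultaneously. The following is a form of Herz's majorization principle \cite{He}.

\begin{lem}\label{lem:herz}
Let $f_1,f_2\ge0$ be covariant kernels, and let $N_i^2=\EE\sum_yf_i(o,y)^2$. For every finitely supported $w\ge0$,
\[
\sum_xw(x)\,\EE\sum_yf_1(o,y)f_2(x,y)\le N_1N_2\|w\|_\op .
\]
\end{lem}

We now sort the regular energies. As $\eta\downarrow0$, the norm $\|\xi_x\|$ increases, and $\eta\|\xi_x\|^2\to\im G(x,x;E)$. By (\ref{har2}),
\[
\PP\big(\|\xi_x\|<\epsilon|G(x,y)|\|\xi_y\|\big)\le8M\epsilon .
\]
Since $G(x,y;E)\neq0$, the probability that $\|\xi_x\|/\|\xi_y\|\to0$ as $\eta\downarrow0$ is therefore zero. Hence the events $\{\im G(x,x;E)>0\}$ and $\{\lim_{\eta\downarrow0}\|\xi_x\|<\infty\}$ do not depend on $x$, up to null sets. They are invariant under $\Gamma$, so each has probability zero or one. We call $E$ {\em extended} if the first has probability one, and {\em real} otherwise. We call $E$ {\em square summable} if the second has probability one. A square summable energy is real. At a real energy all $G(x,y;E)$ and $\sigma_x(E)$ are real numbers, because the matrix $\im G$ is positive semidefinite with zero diagonal.

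The next two lemmas are proved in Section \ref{sec:res}.

\begin{lem}\label{lem:dos}
If $E\in\Sigma^\circ$ is real, there is a compact interval $J\subset(v_-,v_+)$ whose interior contains $\sigma_o(E)$ with positive probability.
\end{lem}

\begin{lem}[Resonances]\label{lem:res}
Let $E\in\Sigma^\circ$ be real, let $\epsilon>0$, and put $t=e^{-(L(E)+4\epsilon)n}$. There are $c>0$ and $N\in(0,\infty]$, with $N<\infty$ if $E$ is square summable, such that the following holds for all large $n$. There exist $\eta>0$ and $T\subset B_n$ with
\begin{equation}\label{T}
p_n(T)\ge\tfrac13,\qquad p_n(x)\le e^{-(h-\epsilon)n}\quad(x\in T).
\end{equation}
For each $x\in T$ there is an event $R_x$ with $\PP(R_x)\ge ct$ on which, at $z=E+i\eta$,
\begin{equation}\label{Rx}
|G(x,x)|\ge1/t,\qquad\|\psi_x\|\le N,\qquad\min_{|\theta|=1}\|e_o-\theta e_x\|\le2e^{-\epsilon n}.
\end{equation}
\end{lem}

Granting these lemmas, we prove the theorem in three steps.

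\medskip\noindent{\bf Step 1:} {\em If $E\in\Sigma^\circ$ is real, then $L(E)\ge2\log(q/r)$, and under A4 also $L(E)\ge h$.}

Apply Lemma \ref{lem:herz} with $w=p_n1_T$ and
\[
f_1(x,y)=|e_x(y)|,\qquad f_2(x,y)=1_{\{|G(x,x)|\ge1/t\}}\,|e_x(y)| .
\]
Here $N_1=1$ and $N_2^2\le2Mt$. On $R_x$ we have $\sum_yf_1(o,y)f_2(x,y)\ge|\langle e_o,e_x\rangle|\ge\frac12$ for large $n$. Thus $ct/6\le(2Mt)^{1/2}\|w\|_\op$, that is,
\begin{equation}\label{key}
e^{-(L(E)+4\epsilon)n}\le C\|w\|_\op^2 .
\end{equation}
In all cases $\|w\|_\op\le\|p_n\|_\op=(r/q)^n$. Under A4, (\ref{T}) gives
\[
\|w\|_\op^2\le C(1+n)^{2\beta}\|w\|_2^2\le C(1+n)^{2\beta}e^{-(h-\epsilon)n}.
\]
Both claims follow from (\ref{key}) on letting $n\to\infty$ and then $\epsilon\to0$.

\medskip\noindent{\bf Step 2:} {\em If $E\in\Sigma^\circ$ is square summable, then $L(E)\ge h$.}

On $R_x$ we have $|e_x(x)|=1/\|\psi_x\|\ge1/N$, hence $|e_o(x)|\ge1/(2N)$ for large $n$. By (\ref{T}), $|T|\ge\frac13e^{(h-\epsilon)n}$. Therefore
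\[
1=\EE\sum_x|e_o(x)|^2\ge\frac{ct\,|T|}{4N^2}\ge\frac{c}{12N^2}\,e^{(h-L(E)-5\epsilon)n},
\]
and again we let $n\to\infty$ and $\epsilon\to0$.

\medskip\noindent{\bf Step 3:} We pass to the spectrum by the averaging argument of Simon and Wolff \cite{SW}. The spectral measure $\nu_x$ of $\delta_x$ has Borel transform $1/(V(x)-\sigma_x(z))$. Freeze the potential off $x$ and integrate $\nu_x$ over the values of $V(x)$ in a bounded interval $J$. The resulting measure has Borel transform $\int_Jdv/(v-\sigma_x(z))$. The imaginary part of this is the angle under which $J$ is seen from $\sigma_x(z)$, which is at most $\pi$. So the averaged measure is absolutely continuous, and its density is $1/\pi$ times the boundary value of that angle.

This has two consequences. First, a Lebesgue null set that depends only on the potential off $x$ almost surely has $\nu_x$-measure zero. Second, $\EE\nu_o(B)>0$ for every Borel set $B\subset\Sigma^\circ$ of positive measure. Indeed, the limiting angle is positive if $\im\sigma_o(E)>0$ or if $\sigma_o(E)$ is interior to $J$. By Lemma \ref{lem:dos}, for each regular $E\in B$ one of these has positive probability for some compact $J\subset(v_-,v_+)$ with rational endpoints. The event $1_B(H)\neq0$ is invariant, so it has probability one.

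If $\nu_x$ has an atom of mass $m$ at $E$, then
\[
\|\psi_x\|^2=\frac{\im G(x,x)}{\eta|G(x,x)|^2}\to\frac1m\qquad(\eta\downarrow0).
\]
The set of $E\in\DD$ at which $\|\psi_x\|$ stays bounded depends only on the potential off $x$. Since $\|\psi_x\|=\|\xi_x\|/|G(x,x)|$, Step 2 and Fubini's theorem show that this set is almost surely Lebesgue null. Hence no $\nu_x$ has an atom in $\DD$. This proves (i).

The singular part of $\nu_x$ is carried by the energies where $|G(x,x;E+i\eta)|\to\infty$. At those energies $\sigma_x(E+i\eta)$ has a real limit, a condition that does not involve $V(x)$. By Step 1, every energy in the set named in (ii) is extended. So the condition holds on a Lebesgue null subset of that set, almost surely, and this subset has $\nu_x$-measure zero. This proves (ii). \qed

\section{Proof of Theorem \ref{th:ac}}\label{sec:ac}

We bound the exponent at the edge $E_+$, where the Green function has one sign, and then show that the bound persists nearby. For the second part we need an estimate that is uniform in the energy. It is proved in Appendix A.

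\begin{lem}\label{lem:frac}
Let $F_z(x)=\EE\sum_y|e_o(y)||e_x(y)|$. For $s\in(0,1)$ there is $C_s$ such that $\EE|G(o,x;z)|^s\le C_sF_z(x)^s$ for all $x$ and all $z$ with $\im z>0$.
\end{lem}

\noindent{\bf Step 1:} {\em The bound at the edge.} This step does not use A4. A theorem of Guivarc'h \cite[Theorem 7.8]{Wo} says that the Green function of a random walk on a nonamenable group is finite at the spectral radius. In our notation,
\begin{equation}\label{G0}
G_0(x,y):=\sum_{m\ge0}r^{-m-1}A^m(x,y)<\infty .
\end{equation}
For real $E_0>E_+$ the Neumann series gives
\begin{equation}\label{paths}
-G(x,y;E_0)=\sum_{m\ge0}\ \sum_{x=x_0\sim\dots\sim x_m=y}\ \prod_{i=0}^m\frac1{E_0-V(x_i)}\ \le\ G_0(x,y).
\end{equation}
We define $G(x,y;E_+)$ as the monotone limit, so that (\ref{paths}) holds for $E_0\ge E_+$. Keep only the $q^np_n(x)$ paths of length $n$ from $o$ to $x$, and apply Jensen's inequality to their average. This gives
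\[
\EE\log|G(o,x;E_0)|\ge\log(q^np_n(x))-(n+1)\EE\log(E_0-V(o)).
\]
Averaging over $p_n$, we obtain
\begin{equation}\label{edge}
\limsup_{n\to\infty}\frac{u_n(E_0)}n\le h-\kappa(E_0),\qquad\kappa(E_0):=\log q-\EE\log(E_0-V(o)).
\end{equation}
Condition (\ref{weak}) says that $\kappa(E_+)>0$.

\medskip\noindent{\bf Step 2:} {\em Decay at the edge.} Fix $x$. The variable $Y(y)=r/(E_+-V(y))$ lies in $(0,1)$ almost surely. Choose an integer $k$ with $\EE Y(o)^k\le1/(4q)$, and put $\theta=2^{-1/k}$. A path from $y$ to $x$ visits at least $d(y,x)$ distinct vertices. So Minkowski's inequality applied to (\ref{paths}) gives
\[
\EE|G(y,x;E_+)|^k\le(4q)^{-d(y,x)}G_0(y,x)^k .
\]
Let $W(y)=\theta^{d(y,x)}G_0(y,x)$. Then $\PP(|G(y,x;E_+)|>W(y))\le(2q)^{-d(y,x)}$, which is summable in $y$. By the Borel--Cantelli lemma there is an almost surely finite random variable $Z$ such that
\begin{equation}\label{dom}
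|G(y,x;E_+)|\le Z\,W(y)\qquad\text{for all }y .
\end{equation}

\medskip\noindent{\bf Step 3:} {\em Continuity at the edge.} Lemma \ref{lem:herz} gives $\sum_yw(y)F_z(y)\le\|w\|_\op$ for $w\ge0$. Taking $w=F_z1_{B_R}$ and using A4, we find
\begin{equation}\label{l2}
\|F_z1_{B_R}\|_2\le C(1+R)^\beta .
\end{equation}
The same bound holds for $G_0(o,\cdot)$. To see this, apply Lemma \ref{lem:herz} with $f_1=f_2$ the nonnegative kernel of $(E'-A)^{-1/2}$, for which $N_1N_2\le G_0(o,o)$, and let $E'\downarrow r$.

It follows that $W\in\ell^2$. By (\ref{dom}), $G(\cdot,x;E_+)$ is a square summable solution of $(H-E_+)f=\delta_x$. For $\im z>0$ we therefore have
\begin{equation}\label{resid}
G(o,x;z)-G(o,x;E_+)=(z-E_+)\sum_yG(o,y;z)G(y,x;E_+).
\end{equation}
Let $S_z=\sum_y|G(o,y;z)|W(y)$, and choose $s<1$ so close to $1$ that $\theta^sq^{1-s}<1$. There are at most $q^R$ vertices at distance $R$ from $x$. Lemma \ref{lem:frac}, H\"older's inequality on each sphere, the Cauchy--Schwarz inequality and (\ref{l2}) yield
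\begin{align*}
\EE S_z^s&\le C_s\sum_{R\ge0}\theta^{sR}q^{(1-s)R}\Big(\sum_{d(y,x)=R}F_z(y)G_0(y,x)\Big)^s\\
&\le C\sum_{R\ge0}(\theta^sq^{1-s})^R(1+R)^{2\beta s}<\infty,
\end{align*}
with $C$ depending on $x$ and $s$ but not on $z$. The modulus of (\ref{resid}) is at most $|z-E_+|ZS_z$. Hence $G(o,x;z)\to G(o,x;E_+)$ in probability as $z\to E_+$ in the upper half plane. By Fatou's lemma the same holds as $E\to E_+$ through regular energies. The limit is not zero, and (\ref{logmom}) gives uniform integrability of the logarithms. Thus $u_n(E)\to u_n(E_+)$ for each $n$.

By (\ref{edge}) we can fix $n$ with $u_n(E_+)+8M<nh$. Then (\ref{fekete}) shows that $L(E)<h$ for all regular $E$ in some interval $(E_+-\delta,E_+)$. If $\delta\le v_+-v_-$, this interval lies in $\Sigma^\circ$, so it belongs to $\DD$ up to a deterministic null set. By Step 3 of Section \ref{sec:crit}, that null set almost surely carries no spectral measure. Theorem \ref{th:crit} now completes the proof. \qed

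\section{Proof of Theorem \ref{th:cont}}\label{sec:cont}

Without A4 we use subharmonicity in the energy, a device applied to trees in \cite{ASW}. For $\delta>0$, the harmonic measure of $\mathbb C\setminus(-\infty,E_+]$ seen from $E_0=E_++\delta$ is
\[
dm_\delta(E)=\frac{\sqrt\delta\;dE}{\pi\sqrt{E_+-E}\,(E_+-E+\delta)},\qquad E<E_+ .
\]
The function $G(o,x;\cdot)$ is a difference of Borel transforms of two finite positive measures $\nu$ on $(-\infty,E_+]$. Write $z=E_++\zeta^2$ with $\operatorname{Re}\zeta>0$. For each such $\nu$,
\[
-\int\frac{d\nu(E')}{E'-z}=\frac1\zeta\int\frac{\zeta\,d\nu(E')}{\zeta^2+E_+-E'}
\]
is a product of two functions with nonnegative real part. After a conformal map to the disk, it therefore belongs to the Hardy class $H^p$ for $p<1/2$ \cite{Du}. Jensen's inequality for such functions gives
\[
\log|G(o,x;E_0)|\le\int\log|G(o,x;E+i0)|\,dm_\delta(E).
\]
Here we used that the boundary values on the two sides of the slit have equal moduli. We may take expectations, since $\EE\log^+|G|\le10M$. Using (\ref{fekete}), we get
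\[
u_n(E_0)\ge\int u_n\,dm_\delta\ge n\int L\,dm_\delta-8M .
\]
Together with (\ref{edge}), this gives
\begin{equation}\label{avg}
\int L\,dm_\delta\le h-\kappa(E_++\delta).
\end{equation}
For small $\delta$ we have $\kappa(E_++\delta)>0$. Since $L\ge0$, it follows that $h>0$ and
\begin{equation}\label{mass}
m_\delta\{L<h\}\ge\kappa(E_++\delta)/h .
\end{equation}
As $\delta\to0$, the right side tends to $\kappa(E_+)/h>0$, while $m_\delta$ concentrates at $E_+$. So $\{L<h\}$ has positive measure in every left neighborhood of $E_+$. Small neighborhoods lie in $\Sigma^\circ$, and Theorem \ref{th:crit}(i) shows that the continuous spectrum is not empty.

Now let $V=\lambda V_0$ and $[r-\delta_0,r]\subset\spec(A)$, so that $(E_+-\delta_0,E_+)\subset\Sigma^\circ$. Put $\kappa_0=\log(q/r)$. Fix $\delta$ so small that $m_\delta((-\infty,E_+-\delta_0])\le\kappa_0/(4h)$, and that $\kappa(E_++\delta)\ge\kappa_0/2$ for all small $\lambda$. Then (\ref{mass}) gives $m_\delta(\DD)\ge\kappa_0/(4h)$. Every Borel set $B$ satisfies $m_\delta(B)\le\frac2\pi(|B|/\delta)^{1/2}$, so $|\DD|$ is bounded below independently of $\lambda$. \qed

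On a hyperbolic lattice, $\spec(A)$ does contain an interval $[r-\delta_0,r]$. The symmetry group has a surface subgroup of finite index. Projections over the reduced $C^*$-algebra of a surface group have integer traces, as a consequence of \cite{Ka}, so $\spec(A)$ has finitely many components. The point $r$ is not isolated, because by (\ref{G0}) it is not an eigenvalue.

We also note that $h\le\log q$, so that $h-\kappa_0<2\log(q/r)$ whenever $r<q^{2/3}$. For such graphs, (\ref{avg}) and Theorem \ref{th:crit}(ii) give absolutely continuous spectrum at weak disorder without A4.

\section{Proof of Lemmas \ref{lem:dos} and \ref{lem:res}}\label{sec:res}

Lemma \ref{lem:dos} is a version of Wegner's lower bound on the density of states \cite{We}. The proof below does not require sets with small boundary.

\medskip\noindent{\bf Proof of Lemma \ref{lem:dos}:}
Write $E=E'+v$ with $E'\in\spec(A)$, and choose $J=[v-\delta,v+\delta]\subset(v_-,v_+)$ with $\delta>0$. Take a finitely supported unit vector $\phi$ with $\|(A-E')\phi\|<\delta$. Let $\Lambda$ be a finite set that contains the support of $\phi$ and all its neighbors. By the Schur complement formula, the matrix $(G(x,y;E))_{x,y\in\Lambda}$ is almost surely the inverse of
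\[
\mathcal M(V_\Lambda)=A_\Lambda+V_\Lambda-E-S,\qquad S=\lim_{\eta\downarrow0}1_\Lambda A\,(H_{\XX\setminus\Lambda}-E-i\eta)^{-1}A1_\Lambda .
\]
Subscripts denote restrictions, and the resolvent is extended by zero. The matrix $S$ depends only on the potential off $\Lambda$, and $S\phi=0$. Since $E$ is real in the sense of Section \ref{sec:crit}, $S$ is almost surely real symmetric.

Freeze the potential off $\Lambda$. When $V_\Lambda\equiv v$ we have $\|\mathcal M\phi\|<\delta$, so $\mathcal M$ has an eigenvalue $m$ with $|m|<\delta$. Thus $\Delta=\det\mathcal M$ vanishes at $V_\Lambda\equiv v-m$, an interior point of the cube $J^\Lambda$. The polynomial $\Delta$ is not identically zero. It is affine in each variable, hence harmonic, so it takes both signs in the open cube.

Join a generic point where $\Delta>0$ to a generic point where $\Delta<0$ by changing one coordinate at a time. The sign changes at some step, say in the coordinate $V(x)$. So for an open set of values of the other coordinates, the root of $\Delta$ as a function of $V(x)$ is interior to $J$. By Cramer's rule $G(x,x;E)=\partial_{V(x)}\Delta/\Delta$, so this root is $\sigma_x(E)$. By A3 the open set has positive probability. Hence, for some $x\in\Lambda$, $\sigma_x(E)$ is interior to $J$ with positive probability. The law of $\sigma_x(E)$ does not depend on $x$. \qed

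For Lemma \ref{lem:res} we must compare $\|\xi_x\|$ with $\|\xi_o\|$, although both may diverge as $\eta\downarrow0$. The following bound is proved in Appendix B.

\begin{lem}\label{lem:ratio}
Uniformly for $z$ in a bounded subset of the upper half plane,
\[
\EE\big(\log\|\xi_{X_n}\|-\log\|\xi_o\|\big)^2\le Cn .
\]
\end{lem}

\noindent{\bf Proof of Lemma \ref{lem:res}:}
Write $L=L(E)$, and take $J$ from Lemma \ref{lem:dos}. If $E$ is square summable, then $\|\psi_o\|$ has a finite limit as $\eta\downarrow0$. In that case choose $N<\infty$ so that the event $\{\sigma_o(E)\in J,\ \lim\|\psi_o\|<N\}$ has positive probability. Otherwise put $N=\infty$ and omit the second condition. Denote the probability of this event by $3p$.

\medskip\noindent{\bf Step 1:} {\em Choice of $T$.} The variable
\[
\Theta_x=\frac{\|G^x\delta_o\|}{|\psi_x(o)|\,\|\psi_x\|}
\]
does not depend on $V(x)$. By (\ref{schur}), $G^x\delta_o=\xi_o-\psi_x(o)\xi_x$ and $\xi_x=G(x,x)\psi_x$. Therefore
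\begin{equation}\label{theta}
\Theta_x\le\frac{|G(x,x)|^2}{|G(o,x)|}\,\frac{\|\xi_o\|}{\|\xi_x\|}+|G(x,x)| .
\end{equation}
Take $x=X_n$. By Lemmas \ref{lem:mom} and \ref{lem:ratio}, both $|G(x,x)|$ and $\|\xi_o\|/\|\xi_x\|$ are at most $e^{\epsilon n/4}$, with probability tending to one as $n\to\infty$, uniformly in $\eta\in(0,1]$. By Lemma \ref{lem:lyap},
\[
\limsup_{\eta\downarrow0}\PP\big(|G(o,X_n;E+i\eta)|<e^{-(L+2\epsilon)n}\big)\le\PP\big(|G(o,X_n;E)|\le e^{-(L+2\epsilon)n}\big)\to0 .
\]
So if $n$ is large, and then $\eta$ is small, (\ref{theta}) gives $\PP(\Theta_{X_n}>e^{(L+3\epsilon)n})\le p/2$. By Markov's inequality, the set of $x$ such that
\begin{equation}\label{good}
\PP\big(\Theta_x>e^{(L+3\epsilon)n}\big)\le p
\end{equation}
has $p_n$-measure at least $1/2$. Let $T$ consist of those $x$ in this set for which $0<p_n(x)\le e^{-(h-\epsilon)n}$. Since $-\frac1n\log p_n(X_n)\to h$, we obtain (\ref{T}) for large $n$.

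\medskip\noindent{\bf Step 2:} {\em Construction of $R_x$.} For $x\in T$ let
\[
Q_x=\big\{\operatorname{dist}(\sigma_x(z),J)\le t/2,\quad\|\psi_x\|\le N,\quad\Theta_x\le e^{(L+3\epsilon)n}\big\}.
\]
After decreasing $\eta$, the first two conditions hold together with probability at least $2p$. This probability does not depend on $x$, so $\eta$ can be fixed before $T$. By (\ref{good}), $\PP(Q_x)\ge p$. The event $Q_x$ depends only on the potential off $x$. Put
\[
R_x=Q_x\cap\{|V(x)-\sigma_x(z)|\le t\}.
\]
On $Q_x$, the admissible values of $V(x)$ include an interval of length $t$ centered in $J$. For large $n$, A3 gives $\PP(R_x)\ge ct$ with $c>0$ independent of $n$, $\eta$ and $x$.

On $R_x$ the first two inequalities in (\ref{Rx}) hold by definition, and
\[
\|\xi_o-\psi_x(o)\xi_x\|=\Theta_x\,|V(x)-\sigma_x|\,\|\psi_x(o)\xi_x\|\le e^{-\epsilon n}\|\psi_x(o)\xi_x\| .
\]
Normalizing the two vectors gives the third. \qed

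\section{Conclusions}\label{sec:concl}

On a homogeneous nonamenable graph, the Anderson model is delocalized at the energies of $\Sigma^\circ$ where the Lyapunov exponent of its Green function is smaller than the entropy of the random walk. At weak disorder this happens near the top of the spectrum. It gives continuous spectrum on every such graph, and an interval of purely absolutely continuous spectrum under rapid decay, in particular on every hyperbolic lattice. We have not determined whether singular continuous spectrum can occur in $\DD$ when rapid decay fails. Nor have we shown that $\DD$ fills the interior of the unperturbed band as the disorder vanishes.

\section{Appendix A: Estimates on $G(x,y;z)$}

\noindent{\bf Proof of Lemma \ref{lem:har}:}
Let $\phi\in\ell^2$ be independent of $V(y)$, and write $\zeta=V(y)-\sigma_y$ and $b=\psi_y(x)\langle\phi,\psi_y\rangle$. By (\ref{schur}),
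\[
\langle\phi,\xi_x\rangle=\langle\phi,G^y\delta_x\rangle+\frac b\zeta,\qquad G(x,y)\langle\phi,\xi_y\rangle=\frac b{\zeta^2}.
\]
Consider the event $|\langle\phi,\xi_x\rangle|<\epsilon|G(x,y)\langle\phi,\xi_y\rangle|$. It is empty if $b=0$. Otherwise it reads $|\zeta(1+\alpha\zeta)|<\epsilon$, where $\alpha=\langle\phi,G^y\delta_x\rangle/b$ does not depend on $V(y)$.

On this event, if $|1+\alpha\zeta|\ge\frac12$, then $|\zeta|<2\epsilon$. If $|1+\alpha\zeta|<\frac12$, then $|\alpha\zeta|>\frac12$, and so
\[
|\zeta+1/\alpha|=\frac{|\zeta(1+\alpha\zeta)|}{|\alpha\zeta|}<2\epsilon .
\]
Thus $V(y)$ lies in one of two intervals of length at most $4\epsilon$, and the conditional probability is at most $8M\epsilon$. The choice $\phi=\delta_w$ gives (\ref{har1}). The choice $\phi=\psi_y/\|\psi_y\|$, which equals $e_y$ up to a phase, gives (\ref{har2}). \qed

\noindent{\bf Proof of Lemma \ref{lem:mom}:}
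The first bound follows from $G(x,x)=1/(V(x)-\sigma_x)$. If $|G(x,y)|>1/\epsilon\ge|G(x,x)|$, then (\ref{har1}) occurs with $w=x$. This gives the second bound. These arguments, and that of Lemma \ref{lem:har}, apply equally to the Green function $G_U$ of $H$ restricted to any $U\subset\XX$.

For $w\in U$, the formula for the self-energy gives
\[
|G_U(w,w)|^{-1}\le|V(w)|+|z|+\sum_{y,y'\sim w}|G_{U\setminus\{w\}}(y,y')| .
\]
Hence $\PP(|G_U(w,w)|<\epsilon)\le C\epsilon$ for bounded $z$.

Now let $x\sim y$ lie in $U$, let $w\in U\setminus\{x,y\}$, and put $g=G_{U\setminus\{w\}}(x,y)$. If $g\ne0$, then (\ref{schur}) gives $G_U(x,y)=g\,(V(w)-\alpha)\,G_U(w,w)$ for some $\alpha$ independent of $V(w)$. Therefore
\[
\PP\big(|G_U(x,y)|<\epsilon^2|G_{U\setminus\{w\}}(x,y)|\big)\le C\epsilon .
\]
Remove one at a time the other neighbors of $x$ and $y$, of which there are at most $2q$. The edge $\{x,y\}$ is then isolated, and its Green function has modulus $|(V(x)-z)(V(y)-z)-1|^{-1}\ge c$. Thus $\PP(|G(x,y)|<c\epsilon^{4q})\le C\epsilon$ for $\epsilon\in(0,1)$. This proves (\ref{logmom}) when $d(x,y)\le1$.

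Write $D(x,y)=-\log|G(x,y)|$. By (\ref{har1}),
\begin{equation}\label{tri}
D(x,w)\le D(x,y)+D(y,w)+R,\qquad R\ge0,\quad\PP(R>s)\le8Me^{-s}\quad(s>0).
\end{equation}
Iterating along a geodesic bounds the $L^2$ norm of the positive part of $D(x,y)$ by $C(1+d(x,y))$. The negative part has an exponential tail, by the second bound of the lemma. \qed

\noindent{\bf Proof of Lemma \ref{lem:herz}:}
For $k\in\Gamma$ put $\phi_i(k)=(\EE f_i(o,ko)^2)^{1/2}$, so that $\|\phi_i\|_2^2=|K|N_i^2$. By covariance and the Cauchy--Schwarz inequality, $\EE f_1(o,ko)f_2(go,ko)\le\phi_1(k)\phi_2(g^{-1}k)$. So the sum to be bounded is at most
\[
\frac1{|K|}\sum_{g,k\in\Gamma}\tilde w(g)\phi_1(k)\phi_2(g^{-1}k)=\frac1{|K|}\langle\phi_1,\tilde w*\phi_2\rangle\le N_1N_2\|w\|_\op .
\]
\qed

\noindent{\bf Proof of Lemma \ref{lem:frac}:}
For $x=o$ we have $F_z(o)=1$, and the claim follows from Lemma \ref{lem:mom}. Let $x\ne o$, and let $\mathcal F$ be generated by the potential off $\{o,x\}$. The Schur complement formula gives $G(o,x)=\tau/\Delta(V(o),V(x))$. Here $\tau$ is $\mathcal F$-measurable, and $\Delta$ is a nonzero polynomial, affine in each variable, with $\mathcal F$-measurable coefficients. Let $\|\Delta\|$ be the sum of the moduli of its four coefficients, and put $\gamma=|\tau|/\|\Delta\|$.

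By A3, $\EE|aV(o)+b|^{-s}\le C_s(|a|+|b|)^{-s}$ for complex $a,b$. Applying this in each variable in turn gives $\EE[|\Delta|^{-s}\,|\,\mathcal F]\le C_s\|\Delta\|^{-s}$. Also $|\Delta|\le C\|\Delta\|$, since $V$ is bounded. Hence
\begin{equation}\label{rev}
\EE\big[|G(o,x)|^s\,\big|\,\mathcal F\big]\le C_s\gamma^s,\qquad\gamma\le C|G(o,x)| .
\end{equation}
Use (\ref{har2}) twice with $\epsilon=1/(32M)$, exchanging the roles of $o$ and $x$. Given $\mathcal F$, with probability at least $1/2$ we have both
\[
|\langle e_o,e_x\rangle|\,\|\xi_o\|\ge\epsilon|G(o,x)|\,\|\xi_x\|\quad\text{and}\quad|\langle e_o,e_x\rangle|\,\|\xi_x\|\ge\epsilon|G(o,x)|\,\|\xi_o\| .
\]
The norms cancel in the product, which gives $|\langle e_o,e_x\rangle|\ge\epsilon|G(o,x)|\ge\epsilon\gamma/C$. Therefore $\EE\gamma\le C\,\EE|\langle e_o,e_x\rangle|\le CF_z(x)$. The lemma follows from (\ref{rev}) and $\EE\gamma^s\le(\EE\gamma)^s$. \qed

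\section{Appendix B: Lyapunov Exponent $L(E)$}

Let $\mu$ be the uniform measure on the symmetric set $\{g\in\Gamma:go\sim o\}$. We realize the walk as $X_n=g_1\cdots g_no$, with $g_i$ independent of law $\mu$. Write $V^g(y)=V(gy)$. The map
\[
\mathcal T:(V,(g_1,g_2,\dots))\mapsto(V^{g_1},(g_2,g_3,\dots))
\]
preserves $\PP$. It is also mixing. Indeed, let $f$ and $f'$ be bounded functions of the first $R$ steps and of the potential in $B_R$. For $n>R$, the covariance of $f$ and $f'\circ\mathcal T^n$ is at most $C\,\PP(d(o,X_n)\le2R)$. This tends to zero because $p_n(x)\le(r/q)^n$.

\medskip\noindent{\bf Proof of Lemma \ref{lem:lyap}:}
Let $D(x,y)=-\log|G(x,y;E)|$. It is integrable by (\ref{logmom}) and satisfies (\ref{tri}), where $\EE R\le8M$. Conditioning on the walk and using stationarity, we get
\[
u_{n+m}\le u_n+u_m+8M .
\]
Moreover $u_n\ge-10M$. By Fekete's lemma, $u_n/n$ converges to the infimum $L$ in (\ref{fekete}), and $0\le L<\infty$.

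Fix $k$, and write $n=jk+i$ with $0\le i<k$. Repeated use of (\ref{tri}) gives
\[
D(o,X_n)\le\sum_{l=0}^{j-1}D(X_{lk},X_{(l+1)k})+D(X_{jk},X_n)+R',\qquad R'\ge0,\quad\EE R'\le8Mj .
\]
The terms of the sum are $D(o,X_k)\circ\mathcal T^{lk}$, and $\mathcal T^k$ is ergodic. By the ergodic theorem, the sum divided by $j$ converges to $u_k$ in $L^1$. The middle term is bounded in $L^1$ for fixed $k$. Consequently
\[
\limsup_{n\to\infty}\EE\Big(\frac{D(o,X_n)}n-L\Big)^+\le\Big(\frac{u_k}k-L\Big)^++\frac{8M}k,
\]
and the right side tends to zero as $k\to\infty$. Since the mean of $D(o,X_n)/n-L$ also tends to zero, so does its $L^1$ norm. \qed

\noindent{\bf Proof of Lemma \ref{lem:ratio}:}
We use Ball's Markov type inequality \cite{Ba}. For fixed $z$, the function $f(V)=\log\|\xi_o\|$ is bounded, and $f(V^g)=\log\|\xi_{go}\|$. Because $\mu$ is symmetric, the operator $Pf(V)=\sum_g\mu(g)f(V^g)$ is a self-adjoint contraction on the square integrable functions of $V$. Since $1-a^n\le n(1-a)$ for $a\in[-1,1]$,
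\begin{align*}
\EE\big(\log\|\xi_{X_n}\|-\log\|\xi_o\|\big)^2&=2\langle f,(1-P^n)f\rangle\le2n\langle f,(1-P)f\rangle\\
&=n\,\EE\big(\log\|\xi_{X_1}\|-\log\|\xi_o\|\big)^2 .
\end{align*}
For neighbors $x$ and $y$, (\ref{har2}) shows that
\[
\log\|\xi_y\|-\log\|\xi_x\|\le-\log|G(x,y)|+s
\]
outside an event of probability $8Me^{-s}$. The same holds with $x$ and $y$ exchanged. By (\ref{logmom}), the last expectation is therefore bounded uniformly for $z$ in a bounded set. \qed

\begin{thebibliography}{99}

\bibitem{AL} A. Aggarwal, P. Lopatto, {\em Mobility edge for the Anderson model on the Bethe lattice}, arXiv:2503.08949, 2025.

\bibitem{AM} M. Aizenman, S. Molchanov, {\em Localization at large disorder and at extreme energies: an elementary derivation}, Comm. Math. Phys. 157 (1993), 245--278.

\bibitem{ASW} M. Aizenman, R. Sims, S. Warzel, {\em Stability of the absolutely continuous spectrum of random Schr\"odinger operators on tree graphs}, Probab. Theory Related Fields 136 (2006), 363--394.

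\bibitem{AW1} M. Aizenman, S. Warzel, {\em Resonant delocalization for random Schr\"odinger operators on tree graphs}, J. Eur. Math. Soc. 15 (2013), 1167--1222.

\bibitem{AW2} M. Aizenman, S. Warzel, {\em Absence of mobility edge for the Anderson random potential on tree graphs at weak disorder}, Europhys. Lett. 96 (2011), 37004.

\bibitem{AW3} M. Aizenman, S. Warzel, {\em Boosted Simon--Wolff spectral criterion and resonant delocalization}, Comm. Pure Appl. Math. 69 (2016), 2195--2218.

\bibitem{Ba} K. Ball, {\em Markov chains, Riesz transforms and Lipschitz maps}, Geom. Funct. Anal. 2 (1992), 137--172.

\bibitem{Ch} I. Chatterji, {\em Introduction to the rapid decay property}, Contemp. Math. 691 (2017), 53--72.

\bibitem{CMB} A. Chen, J. Maciejko, I. Boettcher, {\em Anderson localization transition in disordered hyperbolic lattices}, Phys. Rev. Lett. 133 (2024), 066101.

\bibitem{CM} M. Cranston, T. Mountford, {\em Lyapunov exponent for the parabolic Anderson model in $R^d$}, J. Funct. Anal. 236 (2006), 78--119.

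\bibitem{Du} P. Duren, ``Theory of $H^p$ Spaces'', Academic Press, 1970.

\bibitem{FHS} R. Froese, D. Hasler, W. Spitzer, {\em Absolutely continuous spectrum for the Anderson model on a tree: a geometric proof of Klein's theorem}, Comm. Math. Phys. 269 (2007), 239--257.

\bibitem{dlH} P. de la Harpe, {\em Groupes hyperboliques, alg\`ebres d'op\'erateurs et un th\'eor\`eme de Jolissaint}, C. R. Acad. Sci. Paris 307 (1988), 771--774.

\bibitem{He} C. Herz, {\em Sur le ph\'enom\`ene de Kunze--Stein}, C. R. Acad. Sci. Paris 271 (1970), 491--493.

\bibitem{Jol} P. Jolissaint, {\em Rapidly decreasing functions in reduced $C^*$-algebras of groups}, Trans. Amer. Math. Soc. 317 (1990), 167--196.

\bibitem{KV} V. Kaimanovich, A. Vershik, {\em Random walks on discrete groups: boundary and entropy}, Ann. Probab. 11 (1983), 457--490.

\bibitem{Ka} G. Kasparov, {\em Lorentz groups: $K$-theory of unitary representations and crossed products}, Soviet Math. Dokl. 29 (1984), 256--260.

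\bibitem{KLW} M. Keller, D. Lenz, S. Warzel, {\em Absolutely continuous spectrum for random operators on trees of finite cone type}, J. Anal. Math. 118 (2012), 363--396.

\bibitem{Kl} A. Klein, {\em Extended states in the Anderson model on the Bethe lattice}, Adv. Math. 133 (1998), 163--184.

\bibitem{KS} A. Klein, C. Sadel, {\em Absolutely continuous spectrum for random Schr\"odinger operators on the Bethe strip}, Math. Nachr. 285 (2012), 5--26.

\bibitem{KFH} A. Koll\'ar, M. Fitzpatrick, A. Houck, {\em Hyperbolic lattices in circuit quantum electrodynamics}, Nature 571 (2019), 45--50.

\bibitem{NX} J. Nolen, J. Xin, {\em Variational principle of KPP front speeds in temporally random shear flows with applications}, arXiv:math/0509263, 2005.

\bibitem{OAI} OpenAI, {\em Absolutely continuous spectrum for weak-disorder Anderson models in dimensions at least three}, preprint, September 2026, github.com/openai/math.

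\bibitem{Sa} C. Sadel, {\em Anderson transition at two-dimensional growth rate on antitrees and spectral theory for operators with one propagating channel}, Ann. Henri Poincar\'e 17 (2016), 1631--1675.

\bibitem{Sh} M. Shamis, {\em Resonant delocalization on the Bethe strip}, Ann. Henri Poincar\'e 15 (2014), 1549--1567.

\bibitem{SW} B. Simon, T. Wolff, {\em Singular continuous spectrum under rank one perturbations and localization for random Hamiltonians}, Comm. Pure Appl. Math. 39 (1986), 75--90.

\bibitem{We} F. Wegner, {\em Bounds on the density of states in disordered systems}, Z. Phys. B 44 (1981), 9--15.

\bibitem{Wo} W. Woess, ``Random Walks on Infinite Graphs and Groups'', Cambridge University Press, 2000.

\end{thebibliography}

\end{document}
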